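\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calL}{\mathcal{L}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{{\bf Halving the Rank: Improved Algorithms for Minrank, Orthogonality Dimension, and Linear Index Coding}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider a partial $n \times n$ matrix with ones on the diagonal and zeros or missing values elsewhere, and suppose that it has a completion of constant rank $d$. Such instances of low-rank matrix completion capture the minrank of digraphs, linear index coding, and the orthogonality dimension of graphs. The efficient algorithms known for them return completions of rank $n^{1-\Theta(1/d)}$. This form of the exponent is inherent in coloring algorithms that use only the clique number or the vector chromatic number of the input.

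We improve the dependence on $d$ exponentially. For every fixed $d$ and $\rho>0$, we give a deterministic quasi-polynomial time algorithm that finds a completion of rank $O(n^{1-1/\log_2(2d)+\rho})$. It works over every fixed finite field, and over the reals whenever the promised completion is positive semi-definite or has bounded entries. In the real case, the promised completion may also have small errors.

These results follow from a theorem on homomorphisms. For every fixed graph $H$ with clique number $\omega$, the $H$-colorable graphs can be colored in quasi-polynomial time with $O(n^{1-1/\log_2(2\omega)+\rho})$ colors, however large the chromatic number of $H$ is. The proof locates, in an arbitrary graph, a dense induced subgraph on which random walks spread out within $O(\log\log n)$ steps. It then uses this subgraph to halve the clique number of the target at the price that earlier algorithms pay to decrease it by one.
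\end{abstract}

\section{Introduction}

A partial matrix is a matrix in which some entries are replaced by the symbol $\perp$, and a completion is obtained by substituting values for these entries. Finding a completion of low rank is a basic task in machine learning, information theory, and combinatorics. This paper concerns its worst-case complexity on the following family of instances. A {\em fitting pattern} is a square partial matrix whose diagonal entries are $1$ and whose other entries lie in $\{0,\perp\}$. It is described by a digraph, with an arc $(u,v)$ for each prescribed zero.

Fitting patterns arise in several areas. The smallest rank of a completion over a given field is the {\em minrank} of the complement digraph, which Haemers~\cite{Haemers81} introduced as an upper bound on the Shannon capacity. Bar-Yossef, Birk, Jayram, and Kol~\cite{BBJK11} showed that it equals the optimal length of a linear code for the {\em index coding} problem~\cite{BirkKol06}, where a sender broadcasts to receivers that already hold some of the messages. For symmetric patterns, the smallest rank of a real positive semi-definite completion is the {\em orthogonality dimension} of the graph, a quantity that originates in the orthonormal representations of Lov\'asz~\cite{Lovasz79}.

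Fitting patterns are also the main source of hardness results for matrix completion. Peeters~\cite{Peeters96} proved that it is $\NP$-hard to decide whether rank $3$ can be achieved. Hardt, Meka, Raghavendra, and Weitz~\cite{HMRW14} studied what happens when a completion of rank $d$ is promised and the algorithm may return one of larger rank. For completions with bounded entries they ruled out every constant rank, conditionally on the hardness of approximate graph coloring. Chawin and Haviv~\cite{CH23,CH25} obtained $\NP$-hardness for a gap of $d$ versus $2^{(1-o(1))d/2}$, along with versions that tolerate entrywise errors. Recently, Fei, Minzer, and Wang~\cite{FMW26} proved that coloring a $3$-colorable graph with any constant number of colors is $\NP$-hard, which makes the result of~\cite{HMRW14} unconditional. The rank that an efficient algorithm can guarantee must therefore grow with the dimension $n$, and the question that remains is how fast.

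On the algorithmic side, the known guarantees have the form $n^{1-\Theta(1/d)}$. They come from properly coloring the underlying graph, since a coloring with $r$ colors gives a completion of rank $r$. The method of Wigderson~\cite{Wigderson83} already yields a bound of this form, because passing to the neighborhood of a vertex lowers the rank by one. Semi-definite programming improves the constants. For orthogonality dimension $d$, the algorithm of Karger, Motwani, and Sudan~\cite{KMS98} uses $\widetilde{O}(n^{1-3/(d+1)})$ colors (see also~\cite{Haviv19}), and Deguchi, Kawarabayashi, Yoneda, and Yoneda~\cite{DKYY26} recently brought the exponent down to about $1-4/d$. For minrank $d$ over $\F_2$, Chlamt\'a\v{c} and Haviv~\cite{ChlH14} construct linear index codes of length $\widetilde{O}(n^{1-g(d)})$, where $g(d)=\Theta(1/d)$.

These methods cannot do essentially better. Passing to neighborhoods exploits only the absence of a clique of size $d+1$, and the semi-definite algorithms exploit a vector coloring. There are graphs with clique number at most $d$ and chromatic number $n^{1-O(1/d)}$~\cite{Spencer77}, and there are vector $d$-colorable graphs with chromatic number $n^{1-O(1/d)}$~\cite{FLS04}.

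\subsection{Our Contribution}

We show that $1/d$ can be replaced by $1/\log d$ if one allows {\em quasi-polynomial} time, that is, time $2^{(\log n)^{O(1)}}$. The hidden constants in all our statements depend on the fixed parameters, and logarithms are in base $2$. We start with finite fields.

\begin{theorem}\label{thm:IntroField}
Fix a finite field $\F$, a positive integer $d$, and a real number $\rho>0$. There is a deterministic quasi-polynomial time algorithm that, given an $n\times n$ fitting pattern with a completion of rank at most $d$ over $\F$, finds a completion of rank
\[ O\big(n^{1-1/\log(2d)+\rho}\big). \]
\end{theorem}

Equivalently, given an index coding instance with $n$ receivers that has a linear code of length $d$, the algorithm finds a linear code of the above length. The side information need not be symmetric.

Over the reals, we treat the two settings considered in~\cite{HMRW14,CH25}.

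\begin{theorem}[Simplified]\label{thm:IntroReal}
Fix a positive integer $d$ and real numbers $\theta \geq 1$ and $\rho>0$. There is a deterministic quasi-polynomial time algorithm that, given an $n \times n$ fitting pattern with a real completion of rank at most $d$ that is positive semi-definite or has entries in $[-\theta,\theta]$, finds a positive semi-definite completion with entries in $\{0,1\}$ and rank $O(n^{1-1/\log(2d)+\rho})$.
\end{theorem}

The full statement (Theorem~\ref{thm:real}) allows the promised matrix to deviate from the prescribed entries. For symmetric patterns, an error of $1/(3\sqrt{d})$ per entry only changes $\log(2d)$ to $\log(4d)$, and the returned completion is still exact.

Both theorems are derived from a general result. For a graph $H$, a graph is {\em $H$-colorable} if it admits a homomorphism to $H$.

\begin{theorem}[Simplified]\label{thm:IntroHom}
Fix a graph $H$ with clique number $\omega$ and a real number $\rho>0$. There is a deterministic quasi-polynomial time algorithm that properly colors every $H$-colorable graph on $n$ vertices with $O(n^{1-1/\log(2\omega)+\rho})$ colors.
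\end{theorem}

The important feature of Theorem~\ref{thm:IntroHom} is that the exponent depends on the clique number of $H$ alone. The targets relevant to rank $d$ have clique number $d$, whereas their chromatic number is exponential in $d$~\cite{ChlH14,FW81}. Hence the special case of complete targets, namely the coloring of $k$-colorable graphs with $n^{1-\Omega(1/\log k)}$ colors, would give nothing better than the earlier bound of $n^{1-\Theta(1/d)}$. It is also essential that $H$ is fixed, as the graphs of~\cite{Spencer77} show.

We point out three limitations. The running time is quasi-polynomial, while the earlier algorithms run in polynomial time. The improvement is for large $d$, and for small $d$ the semi-definite algorithms use fewer colors. Finally, our results apply to fitting patterns and not to arbitrary partial matrices.

\subsection{Proof Technique}

We outline the proof of Theorem~\ref{thm:IntroHom}. It suffices to find a large independent set. Let $c$ be an unknown homomorphism from the input graph $G$ to $H$, call its values {\em labels}, and suppose that we seek an independent set of size about $s$. If the average degree is below $n/s$, the greedy algorithm finds one. Otherwise, Wigderson's algorithm moves to the neighborhood of a vertex of high degree. This divides the number of vertices by $s$ and lowers the clique number of the set of labels in use by one, so the method succeeds when $s^{\omega} \leq n$. We show that by dividing the number of vertices by only slightly more than $s$, one can {\em halve} this clique number. The requirement then becomes roughly $s^{\log (2\omega)} \leq n$.

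To see where the halving comes from, associate with each vertex $u$ the set $B(u)$ of labels that appear on a noticeable fraction of its neighbors. Describing a vertex by the set of colors that it sees is a familiar device from the study of line digraphs~\cite{HE72,PR81}, and it underlies the reductions in~\cite{CH23,CH25}. Since $H$ is fixed, a constant fraction of the vertices share the same set $B$. Their own labels are adjacent in $H$ to all of $B$, and most of their edges lead to labels in $B$. We thus have two large sets of vertices whose label sets are completely joined in $H$. The clique numbers of these label sets sum to at most $\omega$, so one of them is at most $\omega/2$.

The difficulty is that the sets $B(u)$ depend on $c$. They could be estimated by guessing the labels of a random sample that meets a typical neighborhood, but such a sample has at least about $s=n^{\Omega(1)}$ vertices. Our main technical step shows that on a suitable subgraph, a sample of polylogarithmic size is enough.

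The subgraph is induced by a set $S$ that locally maximizes $e(S)/|S|^{1+\delta}$ for a small constant $\delta$, where $e(S)$ counts the edges inside $S$. This potential goes back to Erd\H{o}s and Simonovits~\cite{ES70}, and Tomon~\cite{Tomon24} studied the strong expansion of its maximizers. Passing to $S$ costs a factor of at most $n^{\delta}$ in the average degree. In return, a subset of measure $\mu$ spans only an $O(\mu^{1+\delta})$ fraction of the edges. As in the theory of Nash inequalities and spectral profiles~\cite{DSC96,GMT06}, this implies that a step of the random walk raises the $L_2$ norm of a density to the power $1-\delta/2$, up to a constant factor. After $O(\log\log n)$ steps the norm is bounded by a constant, and consequently the walk has only polylogarithmically many eigenvalues of magnitude above any fixed threshold. We do not know how to find a true maximizer of the potential. However, the argument needs the sparsity only of the level sets of the walk, and these can be tested directly, as in the work of Arora, Barak, and Steurer~\cite{ABS15}.

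On such a subgraph one can list, in quasi-polynomial time, approximations to the neighborhood statistics of {\em all} vertex sets. This is a form of subspace enumeration~\cite{Kolla11,ABS15}, which we implement in exact arithmetic through Maurey's sampling argument~\cite{Pisier81}. Several works color graphs under the assumption that the input has few large eigenvalues (see, e.g.,~\cite{AG11,BHSV25}), whereas here no such assumption is made. For a different recent use of quasi-polynomial time in the search for independent sets, see Lovett~\cite{Lovett26}.

Each halving step leaves a small fraction of vertices whose labels lie outside the new label set, and the next subgraph might consist of exactly these vertices. We avoid this by extracting many subgraphs that cover the graph roughly evenly, so that one of them contains few exceptions.

\subsection{Outline}
Section~\ref{sec:prel} sets up notation and records some standard facts. Section~\ref{sec:diff} constructs the subgraphs described above and lists their neighborhood statistics. Section~\ref{sec:alg} presents the coloring algorithm for digraphs, which implies Theorem~\ref{thm:IntroHom} (see Corollary~\ref{cor:color}). Section~\ref{sec:app} applies it to matrix completion and proves Theorems~\ref{thm:IntroField} and~\ref{thm:IntroReal}.

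\section{Preliminaries}\label{sec:prel}

All graphs and digraphs are finite and have no loops. A digraph may contain two opposite arcs, and we identify a graph with the digraph that contains both orientations of each of its edges.

\subsection{Digraphs and Homomorphisms}

The {\em underlying graph} of a digraph joins two vertices when there is an arc between them in at least one direction. Edges, degrees, independent sets, and proper colorings of a digraph always refer to its underlying graph. We write $G[S]$ for the subdigraph of $G$ induced by $S$, and $e(S)$ for its number of edges. A {\em homomorphism} from $G$ to $H$ is a map $c:V(G) \to V(H)$ that sends arcs to arcs. If one exists, $G$ is {\em $H$-colorable}.

\begin{definition}\label{def:omega}
A {\em transitive clique} in a digraph $H$ is a sequence of vertices $a_1,\ldots,a_r$ such that $(a_i,a_j)$ is an arc whenever $i<j$. For $A \subseteq V(H)$, let $\omega(A)$ be the largest length of a transitive clique with all its vertices in $A$, and put $\omega(H)=\omega(V(H))$.
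\end{definition}

The vertices of a transitive clique are distinct, because there are no loops. For a graph $H$, the quantity $\omega(H)$ is the usual clique number. Concatenating two transitive cliques gives the following.

\begin{claim}\label{claim:join}
Let $B_1,B_2 \subseteq A \subseteq V(H)$, and suppose that $(a,b)$ is an arc of $H$ for all $a \in B_1$ and $b \in B_2$. Then $\omega(B_1)+\omega(B_2) \leq \omega(A)$.
\end{claim}

We also use the algorithmic form of Tur\'an's theorem: in a graph with $n$ vertices and average degree $\Delta$, the minimum-degree greedy algorithm finds an independent set of size at least $n/(\Delta+1)$.

\subsection{Random Walks}\label{sec:walks}

Let $F$ be a graph with $e \geq 1$ edges and no isolated vertices. Its {\em stationary measure} is given by $\pi(u)=\deg(u)/(2e)$. For real functions on $V(F)$, put
\[ \langle f,g \rangle=\sum_{u}\pi(u)f(u)g(u) \qquad\mbox{and}\qquad \|f\|=\langle f,f \rangle^{1/2}. \]
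Adjoints and operator norms are taken with respect to this inner product. The {\em walk operator} $P$ is defined by
\[ (Pf)(u)=\frac{1}{\deg(u)}\sum_{w:\, w \sim u}f(w). \]
It is self-adjoint and has norm $1$.

Let $\one_X$ denote the indicator of a set $X$, and put $\nu(X,Y)=\langle \one_X,P\one_Y \rangle$. This is the fraction of ordered pairs of adjacent vertices that lie in $X \times Y$. Thus $\nu$ is symmetric and monotone in each argument, $\nu(X,Y) \leq \pi(Y)$, and $\nu(X,X)=e(X)/e$.

A {\em density} is a function $f \geq 0$ with $\sum_u \pi(u)f(u)=1$. The operator $P$ maps densities to densities. The density concentrated at a vertex $u$ is $f_u=\one_{\{u\}}/\pi(u)$, and it satisfies $\|f_u\|^2=1/\pi(u) \leq |V(F)|^2$. The {\em level sets} of a function $f$ are the sets $\{u \mid f(u)>t\}$ with $t \geq 0$.

\subsection{From Distributions to Sets}

The next lemma is the classical method of systematic sampling~\cite{Madow49}.

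\begin{lemma}\label{lemma:sets}
Let $m$ be a positive integer, and let $\sigma$ be a rational probability distribution on a set $V$ with $\sigma(v) \leq 1/m$ for all $v \in V$. One can compute in polynomial time at most $|V|$ subsets of $V$, each of size $m$, such that for every $X \subseteq V$, one of these subsets $T$ satisfies $|T \cap X| \geq \sigma(X) \cdot m$.
\end{lemma}

\begin{proof}
Partition $[0,m)$ into consecutive half-open intervals $I_v$, one for each $v \in V$, where $I_v$ has length $m\sigma(v) \leq 1$. For $x \in [0,1)$, let $T_x$ consist of those $v$ for which $I_v$ contains one of the points $x,x+1,\ldots,x+m-1$. No interval contains two of these points, so $|T_x|=m$. For a uniformly random $x$, each $v$ lies in $T_x$ with probability $m\sigma(v)$, so the expectation of $|T_x \cap X|$ is $\sigma(X)\cdot m$. The set $T_x$ changes only when $x$ passes the fractional part of the left endpoint of some $I_v$. Hence there are at most $|V|$ different sets, and they are easy to compute.
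\end{proof}

\subsection{Matrices Close to the Identity}

The following two bounds are needed only when the promised completion has errors. The first is folklore.

\begin{lemma}\label{lemma:trace}
A real $r \times r$ matrix $N$ with ones on the diagonal and all other entries in $[-\eps,\eps]$ has rank at least $r/(1+r\eps^2)$.
\end{lemma}

\begin{proof}
The trace of $N$ is at most the sum of its singular values. By the Cauchy--Schwarz inequality, $r^2=(\tr N)^2 \leq \rank(N)\cdot\sum_{i,j}N_{i,j}^2 \leq \rank(N)\cdot(r+r^2\eps^2)$.
\end{proof}

\begin{theorem}[\cite{Alon09}]\label{thm:Alon}
There is an absolute constant $c_0>0$ with the following property. If $\frac{1}{2\sqrt{r}} \leq \eps<\frac14$, then every real $r \times r$ matrix whose diagonal entries have magnitude at least $\frac12$ and whose other entries lie in $[-\eps,\eps]$ has rank at least $c_0 \cdot \frac{\log r}{\eps^2\log(1/\eps)}$.
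\end{theorem}

\section{Diffusive Subgraphs}\label{sec:diff}

This section studies the following property of graphs.

\begin{definition}\label{def:diff}
A graph with at least one edge and no isolated vertices is {\em $(J,K)$-diffusive} if $\|P^Jf_u\|^2 \leq K$ for every vertex $u$. A digraph is $(J,K)$-diffusive if its underlying graph is.
\end{definition}

Informally, a walk of $J$ steps from any vertex is spread over a $1/K$ fraction of the graph. We show that every graph has an induced subgraph of nearly the same average degree that is diffusive with $J=O(\log\log n)$ and $K=O(1)$. We then show that the neighborhood statistics of such a subgraph can be enumerated.

\subsection{A Nash-Type Inequality}

We use the notation of Section~\ref{sec:walks}. For $\delta>0$, call a vertex set $X$ {\em $\delta$-sparse} if
\[ \nu(X,X) \leq 4\cdot\pi(X)^{1+\delta}. \]

\begin{lemma}\label{lemma:Nash}
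Let $\delta \in (0,\frac13]$, and let $f$ be a density such that all level sets of $f+Pf$ are $\delta$-sparse. Then
\[ \|Pf\|^2 \leq \frac{32}{\delta}\cdot\|f\|^{2-\delta}. \]
\end{lemma}

\begin{proof}
Put $q=\|f\|^2$ and $g=(f+Pf)/2$. Then $g$ is a density with $\|g\|^2 \leq q$. When $\langle g,Pg \rangle$ is expanded into four terms, all of them are non-negative and two are equal to $\frac14\|Pf\|^2$. Therefore,
\begin{equation}\label{eq:Pf}
\|Pf\|^2 \leq 2\cdot\langle g,Pg \rangle.
\end{equation}
For $t>0$, let $X_t=\{u \mid g(u)>t\}$. These sets are $\delta$-sparse, and Markov's inequality, applied to $g$ and to $g^2$, gives
\begin{equation}\label{eq:Markov}
\pi(X_t) \leq \min(1/t,\,q/t^2).
\end{equation}
If $t \geq s$, then $X_t \subseteq X_s$, and so
\[ \nu(X_s,X_t) \leq \min\big(\nu(X_s,X_s),\,\pi(X_t)\big) \leq \min\big(4\pi(X_s)^{1+\delta},\,q/t^2\big). \]
Note that $g=\int_0^\infty \one_{X_t}\,dt$ and that $\int_0^\infty\min(b,q/t^2)\,dt=2\sqrt{bq}$ for every $b \geq 0$. It follows that
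\[ \langle g,Pg \rangle = 2\int_0^\infty\!\!\int_s^\infty \nu(X_s,X_t)\,dt\,ds \leq 8\sqrt{q}\int_0^\infty \pi(X_s)^{(1+\delta)/2}\,ds. \]
By~\eqref{eq:Markov}, the last integral is at most
\[ \int_0^q s^{-(1+\delta)/2}\,ds+\int_q^\infty q^{(1+\delta)/2}s^{-1-\delta}\,ds = \Big(\frac{2}{1-\delta}+\frac1\delta\Big)\cdot q^{(1-\delta)/2} \leq \frac2\delta\cdot q^{(1-\delta)/2}, \]
where the inequality uses $\delta \leq \frac13$. Hence $\langle g,Pg \rangle \leq \frac{16}{\delta}\cdot q^{1-\delta/2}$, and the lemma follows from~\eqref{eq:Pf}.
\end{proof}

\subsection{Finding a Diffusive Subgraph}

From now on, $\delta$ is the reciprocal of a fixed integer that is at least $3$. For $n \geq 4$, define the integers
\begin{equation}\label{eq:JK}
J=\frac{2}{\delta}\cdot\lceil\log\log n\rceil \qquad\mbox{and}\qquad K=4\cdot\Big(\frac{32}{\delta}\Big)^{2/\delta}.
\end{equation}

\begin{theorem}\label{thm:extract}
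Given a graph $G$ with at most $n$ vertices and average degree at least $\Delta>0$, one can find in time $n^{O(1)}$ a set $S$ such that $G[S]$ is $(J,K)$-diffusive and has average degree at least $\Delta \cdot n^{-\delta}$.
\end{theorem}

\begin{proof}
For a non-empty set $X$ of vertices, put $\varphi(X)=e(X)/|X|^{1+\delta}$. Start with $S=V(G)$, and apply the following rules for as long as possible, always trying the first one before the second.
\begin{enumerate}
\item If $\varphi(S \setminus \{v\})>\varphi(S)$ for some $v \in S$, remove $v$ from $S$.
\item Let $P$ and $f_u$ refer to the graph $G[S]$. If for some $u \in S$ and $0 \leq j<J$, the function $P^jf_u+P^{j+1}f_u$ has a non-empty level set $X$ with $\varphi(X)>\varphi(S)$, replace $S$ by $X$.
\end{enumerate}
Throughout the process we have $\varphi(S)>0$, and in particular $|S| \geq 2$. When the first rule does not apply, the degree of every $v \in S$ in $G[S]$ satisfies
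\[ e(S)-\deg(v) \leq e(S)\cdot(1-1/|S|)^{1+\delta} \leq e(S)\cdot(1-1/|S|). \]
Thus $\deg(v) \geq e(S)/|S|$. This shows that $G[S]$ has no isolated vertices, so the second rule is well defined. It also shows that the stationary measure of $G[S]$ satisfies
\begin{equation}\label{eq:mindeg}
\pi(X) \geq \frac{|X|}{2|S|} \qquad\mbox{for all } X \subseteq S.
\end{equation}

Each application of a rule makes $S$ smaller, and each search for an applicable rule examines $O(n^2J)$ sets. The functions involved have rational values of polynomial bit length, and values of $\varphi$ can be compared exactly because $1/\delta$ is an integer. The process therefore ends in polynomial time.

Consider the final set $S$. The average degree of $G[S]$ is at least $2\varphi(S) \geq 2\varphi(V(G)) \geq \Delta\cdot n^{-\delta}$. By~\eqref{eq:mindeg}, every level set $X$ examined by the second rule satisfies
\[ \nu(X,X)=\frac{e(X)}{e(S)} \leq \Big(\frac{|X|}{|S|}\Big)^{1+\delta} \leq (2\pi(X))^{1+\delta} \leq 4\cdot\pi(X)^{1+\delta}, \]
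so it is $\delta$-sparse. The empty set is $\delta$-sparse as well. Fix $u \in S$, and put $y_j=\log\|P^jf_u\|^2$. Then $y_0 \leq 2\log n$, and Lemma~\ref{lemma:Nash} gives
\[ y_{j+1} \leq \log(32/\delta)+(1-\delta/2)\cdot y_j \qquad\mbox{for all } 0 \leq j<J. \]
Since $(1-\delta/2)^{2/\delta} \leq \frac12$, we have $(1-\delta/2)^J \leq 1/\log n$. We conclude that
\[ y_J \leq \frac{2}{\delta}\cdot\log(32/\delta)+2=\log K, \]
as required.
\end{proof}

\begin{remark}
In a $(J,K)$-diffusive graph, $\tr(P^{2J})=\sum_u\pi(u)\|P^Jf_u\|^2 \leq K$. Hence at most $K\lambda^{-2J}$ eigenvalues of $P$ have magnitude at least $\lambda$. For a fixed $\lambda>0$ and the parameters in~\eqref{eq:JK}, this number is $(\log n)^{O(1)}$.
\end{remark}

\subsection{Listing Neighborhood Statistics}

Let $F$ be a digraph with no isolated vertices, and let $\pi$, $P$, and $f_u$ refer to its underlying graph. Define the {\em out-neighbor operator} $Q$ of $F$ by
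\[ (Qf)(u)=\frac{1}{\deg(u)}\sum_{w:\,(u,w)\text{ is an arc}}f(w). \]
Thus $(Q\one_X)(u)$ is the number of out-neighbors of $u$ in $X$, divided by $\deg(u)$. The adjoint $Q^*$ is given by the same formula with the arcs reversed. The matrices of $Q$ and $Q^*$ are non-negative and entrywise at most that of $P$, and in particular $\|Q\| \leq 1$. If $F$ is a graph, then $Q=P$.

\begin{theorem}\label{thm:list}
Fix a rational number $\lambda \in (0,1)$, and let $J$ and $K$ be as in~\eqref{eq:JK}. Given a $(J,K)$-diffusive digraph $F$ with at most $n$ vertices, one can compute in time $2^{(\log n)^{O(1)}}$ a list $\calL$ of functions on $V(F)$ with the following property. For every $X \subseteq V(F)$, some $g \in \calL$ satisfies $\|Q\one_X-g\| \leq 2\lambda$.
\end{theorem}

\begin{proof}
The operator $R=Q^*Q$ is self-adjoint, and its eigenvalues lie in $[0,1]$. For each vertex $u$, put $k_u=R^Jf_u$. We have $0 \leq k_u \leq P^{2J}f_u$ pointwise, and hence
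\[ \|k_u\|^2 \leq \|P^{2J}f_u\|^2 \leq \|P^{J}f_u\|^2 \leq K. \]
Set
\[ \xi=\lambda^{4J+1}, \qquad t=\Big\lceil \frac{K}{\xi\lambda^2}\Big\rceil, \qquad W=QR^J(R^{2J}+\xi I)^{-1}. \]
Let $\calL$ consist of all functions $W\big(\frac1t\sum_{i=1}^t z_i\big)$ in which each $z_i$ is either the zero function or one of the functions $k_u$. There are at most $(n+1)^t$ of them, and each can be computed exactly in polynomial time. Since $J=O(\log\log n)$, we have $t=(\log n)^{O(1)}$, which gives the claimed running time.

Fix a set $X$. If $u$ is drawn from $\pi$, then the random function $\one_X(u)\cdot k_u$ has squared norm at most $K$, and its expectation is
\[ \sum_{u \in X}\pi(u)\cdot R^Jf_u=R^J\one_X. \]
The average $z$ of $t$ independent copies therefore satisfies $\mathbb{E}\|z-R^J\one_X\|^2 \leq K/t \leq \xi\lambda^2$. Fix an outcome with $\|z-R^J\one_X\| \leq \lambda\sqrt{\xi}$, and put $g=Wz$. Then $g \in \calL$.

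We need two bounds on operator norms. First, since $x^{2J}+\xi \geq 2\sqrt{\xi}\cdot x^J$ for all $x \geq 0$, we have $\|W\| \leq 1/(2\sqrt{\xi})$. Second, $Q-WR^J=\xi \cdot Q(R^{2J}+\xi I)^{-1}$. As $\|Qf\|=\|R^{1/2}f\|$ for every $f$, it follows that
\[ \|Q-WR^J\| \leq \max_{x \in [0,1]}\frac{\xi\sqrt{x}}{x^{2J}+\xi} \leq \lambda. \]
Indeed, the fraction is at most $\sqrt{x} \leq \lambda$ when $x \leq \lambda^2$, and it is at most $\xi/\lambda^{4J}=\lambda$ otherwise. Using $\|\one_X\| \leq 1$, we obtain
\[ \|Q\one_X-g\| \leq \|(Q-WR^J)\one_X\|+\|W\|\cdot\|R^J\one_X-z\| \leq \lambda+\frac{\lambda}{2} \leq 2\lambda. \qedhere \]
\end{proof}

\section{The Coloring Algorithm}\label{sec:alg}

Throughout this section, $H$ is a fixed digraph with $h \geq 1$ vertices. Our recursion produces digraphs that are colorable only after a few vertices are deleted, so we work with the following notion.

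\begin{definition}\label{def:almost}
For $A \subseteq V(H)$ and $\eta \geq 0$, a digraph $G$ on $n$ vertices is {\em $(A,\eta)$-colorable} if there is a set $Z$ of at most $\eta n$ vertices such that $G-Z$ is $H[A]$-colorable.
\end{definition}

None of the algorithms below is given $A$, $Z$, or the homomorphism.

\subsection{Halving the Clique Number}

We first carry out the halving step in a diffusive digraph.

\begin{lemma}\label{lemma:halve}
Fix a rational number $\gamma \in (0,1)$, put $\beta=\gamma\cdot2^{-h-3}$, and let $J$ and $K$ be as in~\eqref{eq:JK}. Given a $(J,K)$-diffusive digraph $F$ with at most $n$ vertices and stationary measure $\pi$, one can compute in time $2^{(\log n)^{O(1)}}$ a list of rational probability distributions on $V(F)$ with the following properties.
\begin{enumerate}
\item\label{itm:flat} Every distribution $\sigma$ in the list satisfies $\sigma(v) \leq 2^{h+1}\cdot\pi(v)$ for all $v$.
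\item\label{itm:good} Let $A \subseteq V(H)$, let $Z \subseteq V(F)$ satisfy $\pi(Z) \leq \beta$, and let $c$ be a homomorphism from $F-Z$ to $H[A]$. Then there are a distribution $\sigma$ in the list and a set $A' \subseteq A$ such that
\[ \omega(A') \leq \omega(A)/2 \qquad\mbox{and}\qquad \sigma(c^{-1}(A')) \geq 1-\gamma. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\tau=\beta/(2h)$ and $\lambda=\tau^2$, and compute the list $\calL$ of Theorem~\ref{thm:list}. For every tuple $(g_a)_{a \in V(H)}$ of functions from $\calL$, proceed as follows. Associate with each vertex $u$ the set
\[ B(u)=\{a \in V(H) \mid g_a(u) \geq \tau\}, \]
and choose a set $B \subseteq V(H)$ that maximizes the number of arcs $(u,w)$ of $F$ with $B(u)=B$. Let $(u,w)$ be a uniformly random arc among these. Add to the output the distribution $\sigma_1$ of $u$ and the distribution $\sigma_2$ of $w$. There are $|\calL|^h$ tuples, so the running time is as claimed.

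Let $e$ be the number of edges of $F$. There are at least $e$ arcs and $2^h$ candidates for $B$, so each arc is selected with probability at most $2^h/e$. A vertex $v$ is the tail of at most $\deg(v)=2e\cdot\pi(v)$ arcs, and it is the head of at most that many. This proves Item~\ref{itm:flat}.

For Item~\ref{itm:good}, put $X_a=c^{-1}(a)$ for each $a \in V(H)$. Consider a tuple that satisfies $\|Q\one_{X_a}-g_a\| \leq 2\lambda$ for all $a$, together with the corresponding $B$, $\sigma_1$, and $\sigma_2$. Call a vertex $v$ {\em accurate} if
\[ |(Q\one_{X_a})(v)-g_a(v)|<\tau \qquad\mbox{for all } a \in V(H). \]
By Markov's inequality, the inaccurate vertices have $\pi$-measure at most $4h\lambda^2/\tau^2=4h\tau^2 \leq \beta$. Note that $2^{h+1}\beta=\gamma/4$. By Item~\ref{itm:flat}, each of the following three events has probability at most $\gamma/4$ over the random arc $(u,w)$:
\[ \mbox{$u$ is inaccurate}, \qquad u \in Z, \qquad w \in Z. \]
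Consider also a fourth event, that $u$ is accurate, $w \notin Z$, and $c(w) \notin B$. An accurate vertex $v$ with $B(v)=B$ satisfies $(Q\one_{X_a})(v)<2\tau$ for every $a \notin B$. It thus has at most $2h\tau\cdot\deg(v)=\beta\cdot\deg(v)$ out-neighbors with a label outside $B$. Summing over $v$, the fourth event holds for at most $2e\beta$ arcs, so its probability is also at most $2^{h+1}\beta=\gamma/4$.

Now define
\[ B_1=\{a \in A \mid (a,b) \mbox{ is an arc of $H$ for all } b \in B\} \qquad\mbox{and}\qquad B_2=A \cap B. \]
With probability at least $1-\gamma$, none of the four events occurs. In that case $c(w) \in B_2$. Moreover, for every $b \in B$ we have $(Q\one_{X_b})(u)>g_b(u)-\tau \geq 0$, so $u$ has an out-neighbor with label $b$. Since $u \notin Z$ and $c$ is a homomorphism, it follows that $c(u) \in B_1$. We have shown that
\[ \sigma_1(c^{-1}(B_1)) \geq 1-\gamma \qquad\mbox{and}\qquad \sigma_2(c^{-1}(B_2)) \geq 1-\gamma. \]
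By Claim~\ref{claim:join}, $\omega(B_1)+\omega(B_2) \leq \omega(A)$, so one of $B_1$ and $B_2$ can serve as $A'$.
\end{proof}

We next pass to arbitrary digraphs. The exceptional set $Z$ is unknown, so we extract many diffusive subdigraphs and make sure that no vertex is used too heavily.

\begin{theorem}\label{thm:step}
Fix a rational number $\gamma \in (0,1)$, and put $\eta=\gamma\cdot2^{-h-5}$. There is a deterministic quasi-polynomial time algorithm that, given a digraph $G$ on $n \geq 4$ vertices and positive integers $\Delta \leq n$ and $m \leq \Delta/(2^{h+1}n^{\delta})$, returns one of the following.
\begin{enumerate}
\item An independent set of size at least $n/(2\Delta+2)$.
\item A list of vertex sets of size $m$ with the following property. Whenever $G$ is $(A,\eta)$-colorable, some set $T$ in the list induces an $(A',\gamma)$-colorable digraph, for some $A' \subseteq A$ with $\omega(A') \leq \omega(A)/2$.
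\end{enumerate}
\end{theorem}

\begin{proof}
Give each vertex an integer {\em load}, initially $0$, and let $U$ denote the current set of vertices with load less than $n$. As long as $|U| \geq n/2$, perform the following round. If $G[U]$ has average degree less than $\Delta$, return the independent set that the greedy algorithm finds in $G[U]$, whose size is at least $n/(2\Delta+2)$. Otherwise, apply Theorem~\ref{thm:extract} to the underlying graph of $G[U]$ to get a set $S \subseteq U$, and increase the load of each $v \in S$ by its degree in $G[S]$.

All loads stay below $2n$, and every round increases their sum, so there are at most $2n^2$ rounds. Suppose that no independent set is returned. Let $S_1,\ldots,S_p$ be the sets that were found, and let $\pi_i$ be the stationary measure of $G[S_i]$. The average degree of $G[S_i]$ is at least $\Delta \cdot n^{-\delta}$, and hence
\[ \pi_i(v) \leq \frac{|S_i|}{2e(S_i)} \leq \frac{n^{\delta}}{\Delta} \qquad\mbox{for all } v \in S_i. \]
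Apply Lemma~\ref{lemma:halve} to each $G[S_i]$. Every distribution that it produces gives each vertex probability at most $2^{h+1}n^{\delta}/\Delta \leq 1/m$. Apply Lemma~\ref{lemma:sets} to each of these distributions, and return the list of all the resulting sets.

Suppose that $|Z| \leq \eta n$ and that $c$ is a homomorphism from $G-Z$ to $H[A]$. When the rounds end, more than $n/2$ vertices have load at least $n$. Computing the total load of all vertices and of the vertices in $Z$, we get
\[ \sum_{i=1}^p 2e(S_i) \geq \frac{n^2}{2} \qquad\mbox{and}\qquad \sum_{i=1}^p 2e(S_i)\cdot\pi_i(Z \cap S_i) \leq 2\eta n^2. \]
Therefore, some $i$ satisfies $\pi_i(Z \cap S_i) \leq 4\eta=\gamma\cdot2^{-h-3}$. For this $i$, Lemma~\ref{lemma:halve} provides a distribution $\sigma$ and a set $A' \subseteq A$ with $\omega(A') \leq \omega(A)/2$ and $\sigma(c^{-1}(A')) \geq 1-\gamma$. By Lemma~\ref{lemma:sets}, some set $T$ in the list has at least $(1-\gamma)m$ vertices in $c^{-1}(A')$. The restriction of $c$ to these vertices shows that $G[T]$ is $(A',\gamma)$-colorable.
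\end{proof}

\subsection{Independent Sets and Colorings}

Iterating Theorem~\ref{thm:step} gives our main technical result.

\begin{theorem}\label{thm:main}
Fix an integer $\ell \geq 1$ and a real number $\rho \in (0,1/\ell)$, and put $\eta_\ell=\frac14\cdot2^{-(h+5)(\ell-1)}$. There is a deterministic quasi-polynomial time algorithm that, given a digraph $G$ on $n$ vertices, returns an independent set of $G$. If $G$ is $(A,\eta_\ell)$-colorable for some $A \subseteq V(H)$ with $\omega(A)<2^\ell$, then this set has size $\Omega(n^{1/\ell-\rho})$.
\end{theorem}

\begin{proof}
We use induction on $\ell$. For $\ell=1$, the algorithm computes a maximal matching and returns the unmatched vertices, which form an independent set. If $\omega(A)<2$, then $H[A]$ has no arcs, so the exceptional set $Z$ meets every edge of $G$. The matching then has at most $|Z| \leq n/4$ edges, and at least $n/2$ vertices are returned.

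Let $\ell \geq 2$. Choose $\delta \leq \rho/2$ whose reciprocal is an integer that is at least $3$, and set
\[ \Delta=\lceil n^{1-1/\ell}\rceil \qquad\mbox{and}\qquad m=\Big\lfloor\frac{\Delta}{2^{h+1}n^{\delta}}\Big\rfloor. \]
If $n<4$ or $m=0$, then $n$ is bounded by a constant, and the algorithm returns a single vertex. Otherwise $m=\Omega(n^{1-1/\ell-\delta})$, and the algorithm applies Theorem~\ref{thm:step} with $\gamma=\eta_{\ell-1}$, for which $\eta=\eta_\ell$. If this yields an independent set, then its size is $\Omega(n^{1/\ell})$, and it is returned. If it yields a list, the algorithm for $\ell-1$ and $\rho/2$ is run on $G[T]$ for every $T$ in the list, and the largest output is returned. This makes quasi-polynomially many calls to a quasi-polynomial time algorithm.

Suppose that $G$ is $(A,\eta_\ell)$-colorable with $\omega(A)<2^\ell$, and that a list was produced. Then some $T$ in the list induces an $(A',\eta_{\ell-1})$-colorable digraph with $\omega(A')<2^{\ell-1}$. By the induction hypothesis, the corresponding call returns an independent set of size $\Omega(m^{1/(\ell-1)-\rho/2})$. The proof is completed by observing that
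\[ \Big(\frac{\ell-1}{\ell}-\delta\Big)\cdot\Big(\frac{1}{\ell-1}-\frac{\rho}{2}\Big) \geq \frac1\ell-\delta-\frac\rho2 \geq \frac1\ell-\rho. \qedhere \]
\end{proof}

The following corollary contains Theorem~\ref{thm:IntroHom} as the case of graphs.

\begin{corollary}\label{cor:color}
Fix a digraph $H$ and a real number $\rho>0$, and put $\ell=\lfloor\log\omega(H)\rfloor+1$, so that $\ell \leq \log(2\omega(H))$. There is a deterministic quasi-polynomial time algorithm that properly colors every $H$-colorable digraph on $n$ vertices with $O(n^{1-1/\ell+\rho})$ colors.
\end{corollary}

\begin{proof}
We may assume that $\rho<1/\ell$. Put $\alpha=1/\ell-\rho \in (0,1)$. Every induced subdigraph of the input is $H$-colorable, and $\omega(H)<2^\ell$. Repeatedly apply Theorem~\ref{thm:main} to the uncolored vertices, giving a new color to each set that it returns. While the number of uncolored vertices lies in $(N/2,N]$, each color covers $\Omega(N^{\alpha})$ vertices, so $O(N^{1-\alpha})$ colors are used in this period. The sum over $N=n,n/2,n/4,\ldots$ is $O(n^{1-\alpha})$.
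\end{proof}

\section{Low-Rank Matrix Completion}\label{sec:app}

For an $n \times n$ fitting pattern $M$, let $G_M$ be the digraph on $\{1,\ldots,n\}$ whose arcs are the pairs $(u,v)$ with $M_{u,v}=0$. The following well-known observation converts colorings into completions.

\begin{claim}\label{claim:complete}
Given a proper coloring of $G_M$ with $r$ colors, consider the matrix whose $(u,v)$ entry is $1$ if $u$ and $v$ have the same color and is $0$ otherwise. This matrix is a completion of $M$, it has rank at most $r$ over every field, and it is positive semi-definite over $\R$.
\end{claim}

\begin{proof}
The diagonal entries are ones, and the prescribed zeros are respected because the coloring is proper. The matrix is the sum of $\one_C\one_C^t$ over the color classes $C$.
\end{proof}

In each of our settings, it thus suffices to exhibit a fixed digraph $H$ with small $\omega(H)$ such that $G_M$ is $H$-colorable. Below, $x \cdot y$ stands for $\sum_i x_iy_i$.

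\subsection{Minrank and Linear Index Coding}

Over a finite field, we use a directed version of the graphs of Peeters~\cite{Peeters96}.

\begin{proof}[Proof of Theorem~\ref{thm:IntroField}]
Let $H$ be the digraph whose vertices are the pairs $(x,y) \in \F^d \times \F^d$ with $x \cdot y=1$, with an arc from $(x,y)$ to $(x',y')$ whenever $x \cdot y'=0$. It is finite and has no loops. If $(x_1,y_1),\ldots,(x_r,y_r)$ is a transitive clique, then the $r \times r$ matrix $(x_i \cdot y_j)_{i,j}$ is triangular with ones on the diagonal. Its rank is at most $d$, and hence $\omega(H) \leq d$.

A completion of $M$ of rank at most $d$ can be written as $(x_u \cdot y_v)_{u,v}$ with $x_u,y_v \in \F^d$, and then $v \mapsto (x_v,y_v)$ is a homomorphism from $G_M$ to $H$. The theorem follows from Corollary~\ref{cor:color} and Claim~\ref{claim:complete}.
\end{proof}

In an index coding instance, receiver $u$ wants the $u$th of $n$ symbols from $\F$ and knows some of the others. Let $M$ be the fitting pattern with $M_{u,v}=\perp$ exactly when receiver $u$ knows the $v$th symbol. A linear code of length $d$ exists if and only if $M$ has a completion of rank at most $d$~\cite{BBJK11}. Given a proper coloring of $G_M$, the sender can broadcast the sum of the symbols in each color class, and every receiver can then decode. This gives the following.

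\begin{corollary}\label{cor:index}
Fix a finite field $\F$, a positive integer $d$, and $\rho>0$. Given an index coding instance with $n$ receivers that admits a linear code of length $d$ over $\F$, one can find a linear code of length $O(n^{1-1/\log(2d)+\rho})$ in deterministic quasi-polynomial time.
\end{corollary}

\subsection{Real Completions and Orthogonality Dimension}

A real matrix is an {\em $\eps$-completion} of $M$ if it differs from each prescribed entry of $M$ by at most $\eps$. This is the type of error considered in~\cite{HMRW14,CH25}. As in those papers, we make the set of possible labels finite by discretizing a bounded factorization.

\begin{theorem}\label{thm:real}
There is an absolute constant $C$ for which the following holds. Fix a positive integer $d$ and real numbers $\theta \geq 1$, $\eps \geq 0$, and $\rho>0$. Let $M$ be an $n \times n$ fitting pattern that has an $\eps$-completion of rank at most $d$ with entries in $[-\theta,\theta]$. Suppose that one of the following holds.
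\begin{enumerate}
\item\label{itm:r1} $\eps=0$ and $L=\log(2d)$.
\item\label{itm:r2} $M$ is symmetric, $\eps \leq \frac{1}{3\sqrt{d}}$, and $L=\log(4d)$.
\item\label{itm:r3} $M$ is symmetric, $\frac{1}{\sqrt{d}} \leq \eps \leq \frac15$, and $L=C\cdot d\eps^2\log(1/\eps)$.
\end{enumerate}
Then one can find in deterministic quasi-polynomial time an exact positive semi-definite completion of $M$ with entries in $\{0,1\}$ and rank $O(n^{1-1/L+\rho})$.
\end{theorem}

\begin{proof}
Let $N$ be the promised $\eps$-completion, and let $d' \leq d$ be its rank. Among its rows, choose $d'$ that span a parallelepiped of maximum volume. By Cramer's rule, every row of $N$ is a linear combination of the chosen rows with coefficients in $[-1,1]$. After padding with zeros, we can therefore write $N_{u,v}=x_u \cdot y_v$ with $x_u \in [-1,1]^d$ and $y_v \in [-\theta,\theta]^d$.

Let $\eps' \in (\eps,\frac12)$ be a constant, to be specified in each case, and put $\zeta=\frac{\eps'-\eps}{d(1+\theta)}$. Define a finite digraph $H$ as follows. Its vertices are the pairs $(x,y) \in [-1,1]^d \times [-\theta,\theta]^d$ whose coordinates are integer multiples of $\zeta$ and that satisfy $|x \cdot y-1| \leq \eps'$. There is an arc from $(x,y)$ to $(x',y')$ whenever $|x \cdot y'| \leq \eps'$. Since $\eps'<\frac12$, there are no loops.

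Round every coordinate of the vectors $x_u$ and $y_v$ toward zero to a multiple of $\zeta$. This changes each product $x_u \cdot y_v$ by at most $d\zeta(1+\theta)=\eps'-\eps$, so it gives a homomorphism from $G_M$ to $H$. If $M$ is symmetric, the same map is a homomorphism to the graph $H'$ obtained from $H$ by keeping only the arcs whose reverse is also an arc. By Corollary~\ref{cor:color} and Claim~\ref{claim:complete}, it remains to bound $\omega(H)$ in Case~\ref{itm:r1} and $\omega(H')$ in the other two cases.

A transitive clique $(x_1,y_1),\ldots,(x_r,y_r)$ in $H$ defines an $r \times r$ matrix $D=(x_i \cdot y_j)_{i,j}$ of rank at most $d$. Its entries lie in $[-d\theta,d\theta]$, its diagonal entries are within $\eps'$ of $1$, and its entries above the diagonal have magnitude at most $\eps'$. For a clique in $H'$, the last bound also holds below the diagonal.

In Case~\ref{itm:r1}, suppose that $r=d+1$. Then $D$ is singular, and it is entrywise within $\eps'$ of a triangular matrix with determinant $1$ and entries in $[-d\theta,d\theta]$. The determinant is uniformly continuous on the matrices of this size with entries in this range, so this is impossible when $\eps'$ is small enough in terms of $d$ and $\theta$. For such an $\eps'$ we have $\omega(H) \leq d$.

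In Case~\ref{itm:r2}, take $\eps'=\frac{2}{5\sqrt{d}}$, and suppose that $r=2d$. Divide each row of $D$ by its diagonal entry. The off-diagonal entries then have magnitude at most $\frac{\eps'}{1-\eps'} \leq \frac{2}{3\sqrt{d}}$. Lemma~\ref{lemma:trace} gives $\rank(D) \geq 2d/(1+\frac89)>d$, a contradiction. Hence $\omega(H')<2d$.

In Case~\ref{itm:r3}, take $\eps'=1.1\eps<\frac14$. If $r \geq d$, then $\eps' \geq 1/\sqrt{r}$, and Theorem~\ref{thm:Alon} gives $\log r=O(d\eps^2\log(1/\eps))$. The function $\eps^2\log(1/\eps)$ is increasing on $(0,\frac15]$, so $d\eps^2\log(1/\eps) \geq \frac12\log d \geq 1$. The same bound on $\log r$ therefore holds when $r<d$. It follows that $\log(2\omega(H')) \leq L$ for a suitable absolute constant $C$.
\end{proof}

A positive semi-definite matrix with ones on the diagonal has all its entries in $[-1,1]$, so Case~\ref{itm:r1} of Theorem~\ref{thm:real} implies Theorem~\ref{thm:IntroReal}.

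Following~\cite{CH25}, the {\em $\eps$-orthogonality dimension} of a graph is the least $d$ for which its vertices can be mapped to unit vectors in $\R^d$ so that the inner product along every edge has magnitude at most $\eps$. The case $\eps=0$ is the usual orthogonality dimension. Applying Theorem~\ref{thm:real} to the Gram matrix of these vectors, with $\theta=1$, gives the following.

\begin{corollary}\label{cor:OD}
Fix a positive integer $d$ and $\rho>0$. In deterministic quasi-polynomial time, every graph on $n$ vertices with orthogonality dimension at most $d$ can be properly colored with $O(n^{1-1/\log(2d)+\rho})$ colors. If only its $\eps$-orthogonality dimension for $\eps=\frac{1}{3\sqrt{d}}$ is at most $d$, it can be properly colored with $O(n^{1-1/\log(4d)+\rho})$ colors.
\end{corollary}

Our results limit how far the hardness results of~\cite{CH23,CH25,FMW26} can be pushed. For fixed $d$ and $\rho$, distinguishing minrank over a fixed finite field, or orthogonality dimension, at most $d$ from at least $n^{1-1/\log(2d)+\rho}$ is not $\NP$-hard unless $\NP$ has quasi-polynomial time algorithms. It would be interesting to know whether Corollary~\ref{cor:color} can be achieved in polynomial time. The only obstacle in our algorithm is the length of the list in Theorem~\ref{thm:list}.

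\end{document}
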